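\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\Ad}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{A sharp bound on the number of distinct volumes\\ spanned by a nondegenerate point set}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine asymptotically the least number of distinct volumes of simplices spanned by $n$ points in $\RR^d$, when each hyperplane contains $o(n)$ of the points. In every dimension $d\geq2$, the integer points of a ball are asymptotically optimal. In particular, $n$ points in the plane with $o(n)$ on each line span at least $(\frac{3\sqrt3}{2\pi}-o(1))n$ distinct triangle areas, and this is sharp. The main step is an inverse theorem: such a set with $O(n)$ distinct volumes is, after an affine map, a dense subset of a box in a lattice over a number field.
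\end{abstract}

\section{Introduction}
For a finite set $P\subset\RR^d$, let $K(P)$ be the number of distinct nonzero volumes of simplices with vertices in $P$. Erd\H os, Purdy and Straus \cite{EPS} asked how small $K(P)$ can be. Equally spaced points on $d$ parallel lines led them to the following conjecture.

\begin{conj}[Erd\H os--Purdy--Straus]\label{EPSConj}
If $n$ is large and $P\subset\RR^d$ is a set of $n$ points not contained in a hyperplane, then $K(P)\geq\lfloor (n-1)/d\rfloor$.
\end{conj}

Pinchasi \cite{Pin} proved the case $d=2$, following work of Burton and Purdy \cite{BP}. In higher dimensions, Dumitrescu and T\'oth \cite{DT} proved that $K(P)\geq c_dn$ for some $c_d>0$. See \cite{BMP} for related questions.

The example behind Conjecture \ref{EPSConj} is one-dimensional in nature, and it says nothing about sets that are spread out in space. As far as we know, the correct constant for such sets has not been found in any dimension $d\geq 2$. In this paper we will find it in all of them. Let $\omega_d$ be the volume of the unit ball, and define
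\[
\kappa_d=\frac{(d+1)^{(d+1)/2}}{d^{d/2}\,\omega_d}.
\]
The largest simplex in a ball of volume one has volume $\kappa_d/d!$.

\begin{thm}\label{mainThm}
For each $d\geq2$ and $\eps>0$ there exists $\delta>0$ with the following property. If $P\subset\RR^d$ is a set of $n$ points, at most $\delta n$ of which lie on any hyperplane, then
\[
K(P)\geq(\kappa_d-\eps)n.
\]
\end{thm}

The constant $\kappa_d$ is best possible. Indeed, the $n$ points of $\ZZ^d$ nearest to the origin lie in a ball of volume $(1+o(1))n$. Each hyperplane contains $O(n^{1-1/d})$ of them, and each simplex they span has volume in $\frac1{d!}\ZZ$. We have $\kappa_2=3\sqrt3/(2\pi)=0.826\ldots$, $\kappa_3=0.735\ldots$ and $\kappa_4=0.708\ldots$. From then on $\kappa_d$ increases to infinity, in contrast with the constant $1/d$ in Conjecture \ref{EPSConj}. We do not prove that conjecture in full, since our argument does not cover sets with a positive proportion of their points on a hyperplane.

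The proof of Theorem \ref{mainThm} rests on a description of the sets with linearly many volumes. Write $[x_0,\ldots,x_d]=\det(x_1-x_0,\ldots,x_d-x_0)$.

\begin{thm}\label{inverseThm}
For each $d\geq2$ and $C>0$ there exist $\delta>0$, $C'>0$, and a finite list of number fields $F\subset\RR$ with the following property. Let $P\subset\RR^d$ be a set of $n$ points with at most $\delta n$ on any hyperplane, and suppose $K(P)\leq Cn$. Then for some $F$ in the list, an invertible affine map sends $P$ to a set $P'\subset\OO_F^d$ with
\begin{equation}\label{heightBound}
\prod_{\sigma\colon F\to\mathbb{C}}\ \max_{x\in (P')^{d+1}}\big|\sigma([x])\big|\leq C'n.
\end{equation}
\end{thm}

Conversely, \eqref{heightBound} implies $K(P)=O(n)$; see \eqref{idealCount} below.

\begin{cor}\label{superlinear}
Fix $d\geq2$ and $k\geq3$. For sets of $n$ points in $\RR^d$ with $o(n)$ on each hyperplane and no $k$ on a line, $K(P)/n\to\infty$.
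\end{cor}

The geometric part of the proof compares two facts about the hyperplanes spanned by $P$. The first is that if $P$ has few volumes, then many of these hyperplanes are parallel to many segments spanned by $P$. Otherwise, shrinking one edge of the base of a simplex would produce linearly many new volumes at each of many scales. The second fact is that at most $O(n^{d-1})$ typical spanned hyperplanes pass through a given point, and only $O(n)$ points come close to this bound. Applied to points at infinity, the two facts show that many segments spanned by $P$ point in a set of $O(n)$ directions. From there we obtain additive structure, and then a number field.

Once $P$ lies in a lattice over a number field, we view it as a subset of adelic space. We show that almost every volume which is permitted at all places of the field does occur. Theorem \ref{mainThm} then follows from an adelic version of the theorem of Sas \cite{Sas} and Macbeath \cite{Mac} on large simplices in convex bodies.

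Several ideas are borrowed. Section \ref{hyperplaneSec} builds on Beck's theorem \cite{Beck} and on the use of projections in \cite{DT}. We use ultraproducts as in \cite{BGT}, and we combine Freiman's theorem with unit equations as Chang does in \cite{Cha}. The passage through Freiman's theorem to a sharp continuous inequality is in the spirit of the work of Krachun--Petrov \cite{KP} and Conlon--Lim \cite{CL} on sums of dilates. Volumes spanned by dense subsets of $\ZZ^d$ were studied by Bj\"orklund and Fish \cite{BF}.

\section{Technical preliminaries and tools}

\subsection{Determinants}
Define $V(P)=\{[x]\colon x\in P^{d+1}\}$, so that $|V(P)|=2K(P)+1$. For a tuple $v=(v_1,\ldots,v_{d-1})$ of vectors and a set $A$, define
\[
\ell_v(w)=\det(v_1,\ldots,v_{d-1},w),\qquad A_v=A\cap\bigcap_i(A-v_i).
\]
A \emph{base} is a tuple $x=(x_0,\ldots,x_{d-1})$ of $d$ points. We write $v(x)=(x_1-x_0,\ldots,x_{d-1}-x_0)$, so $[x,z]=\ell_{v(x)}(z-x_0)$. If $x$ is affinely independent, then $H(x)$ is the projective hyperplane that it spans. Observe that
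\begin{equation}\label{basicInclusion}
\ell_v(P-P_v)\subset V(P).
\end{equation}
The additive energy $E(P)$ is the number of solutions of $a+b=a'+b'$ in $P$.

\subsection{Ultraproducts}
We will argue by contradiction, taking an ultraproduct of counterexamples. From now until the end of Section \ref{fillSec}, numbers and finite sets are internal objects of a countable ultrapower, and we drop the stars from ${}^*\RR$, ${}^*\ZZ$, and so on. The dimension $d$ is standard, and ``finitely many'' means a standard finite number. Results about finite sets apply by transfer.

We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\leq CY$ for a standard $C$, and $X\sim Y$ if $X\lesssim Y\lesssim X$. We write $o(Y)$ for an infinitesimal multiple of $Y$, and $\st$ for the standard part. When an estimate concerns each member of an internal family, the constant is the same for all members. \emph{Saturation} is the fact that an internal set covered by countably many internal sets is covered by finitely many of them.

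\begin{defn}
A nonempty internal finite set $A\subset\RR^d$ is nondegenerate if each hyperplane contains $o(|A|)$ points of $A$.
\end{defn}

If $A$ is nondegenerate, then $|A|$ is infinite, and each internal subset of size $\gtrsim|A|$ is nondegenerate.

\subsection{Long progressions}
\begin{defn}
A long progression of rank $m$ is a set
\[
G=\Big\{\sum_{i=1}^mn_ig_i\colon n_i\in\ZZ,\ |n_i|\leq N_i\Big\},
\]
where $m$ is standard, each $N_i$ is an infinite integer, and $\sum n_ig_i=0$ has no nonzero integer solution with $n_i=O(N_i)$ for all $i$.
\end{defn}

For standard $t>0$, let $G(t)$ be the progression obtained by replacing $N_i$ with $tN_i$. Then $|G(t)|=(1+o(1))t^m|G|$. Let $\langle G\rangle=\bigcup_tG(t)$, and let $\Lambda(G)$ be the span of $G$ over the standard rationals. These two groups are not internal.

We use Freiman's theorem \cite[Chapter 5]{TV} in the following form.

\begin{thm}\label{Freiman}
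If $X\subset\RR^k$, $|X|$ is infinite, and $|X+X|\lesssim|X|$, then finitely many translates of a long progression $G$ with $|G|\sim|X|$ cover $X$.
\end{thm}

To deduce this from the usual statement, consider the progressions with $\prod N_i\lesssim|X|$ that cover $X$ with finitely many translates, and choose one of least rank. Each $N_i$ is then infinite. A relation with $n_i=O(N_i)$ could be taken primitive. Projecting $\ZZ^m$ along it and applying the discrete John theorem \cite[Chapter 3]{TV} would lower the rank.

\begin{lem}\label{rigidity}
Let $G$ be a long progression and let $E$ be a torsion-free abelian group. Let $\phi\colon\langle G\rangle^k\to E$ be additive in each variable; neither $E$ nor $\phi$ need be internal. Suppose $\phi$ takes finitely many values on an internal set $Y\subset G(t)^k$ with $|Y|\gtrsim|G|^k$. Then $\phi=0$.
\end{lem}
\begin{proof}
Suppose $k=1$. A maximal family of disjoint translates $g+Y$ with $g\in G$ is finite. Hence finitely many translates of $Y-Y$ cover $G$, and $S=\phi(G)$ is finite. All standard multiples of $g_i$ lie in $G$, so $\phi(g_i)=0$. Each $g\in G$ has the form $2g'+\sum\eps_ig_i$ with $g'\in G$ and $|\eps_i|\leq1$. Thus $S\subset\{2s\colon s\in S\}$. Doubling therefore permutes $S$, which forces $S=\{0\}$.

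If $k>1$, then for $\gtrsim|G|^{k-1}$ choices of the last $k-1$ variables, the fiber of $Y$ has size $\gtrsim|G|$. For these choices $\phi$ vanishes identically in the first variable. Now fix the first variable and use induction.
\end{proof}

\begin{rem}\label{rigidityRem}
Two cases will be used repeatedly. First, a subset of $G(t)$ of size $\gtrsim|G|$ spans $\Lambda(G)$; take $\phi$ to be the quotient by its span. Second, if $G\subset\RR^d$ is not contained in a hyperplane, then each $G(t)$ is nondegenerate; take $\phi$ to be a linear form.
\end{rem}

\section{Previous results from geometry and number theory}

\subsection{The Szemer\'edi--Trotter theorem}
By \cite{ST}, a set of $m$ points in a real projective space has $O(m^2/r^3+m/r)$ lines containing at least $r\geq2$ of its points. Summing dyadically, these lines account for
\begin{equation}\label{STsums}
O(m^2/r^2+m\log m)\ \text{ incidences}\qquad\text{and}\qquad O(m^2/r+mL)\ \text{ pairs of points},
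\end{equation}
where $L$ is the largest number of collinear points.

\subsection{Elekes's theorem on rich lines}
\begin{thm}[\cite{El}]\label{Elekes}
For each $c>0$ there exists $c'>0$ with the following property. Let $X,Y\subset\RR$ have at most $n/c$ elements each. Given $cn$ lines that each contain at least $cn$ points of $X\times Y$, some $c'n$ of them are parallel or concurrent.
\end{thm}

\subsection{Unit equations}
\begin{thm}[Evertse--Schlickewei--Schmidt \cite{ESS}]\label{unitEq}
Let $\Gamma\subset\mathbb{C}^\times$ be a group of rank $r$, and let $a_1,\ldots,a_k\neq0$. Then $a_1y_1+\cdots+a_ky_k=1$ has at most $C(k,r)$ solutions in $\Gamma^k$ with no vanishing subsum.
\end{thm}

\subsection{Radial isotropic position}
\begin{thm}[Barthe \cite{Bar}; see also Forster \cite{For}]\label{isotropy}
Let $y_1,\ldots,y_n\in\RR^m$ be nonzero. Suppose each subspace of dimension $0<k<m$ contains fewer than $kn/m$ of them. Then there exists $T$ with $|\det T|=1$ so that the vectors $u_i=Ty_i/|Ty_i|$ satisfy $\sum_i\langle u_i,\omega\rangle^2=n/m$ for each unit vector $\omega$.
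\end{thm}

\subsection{Number fields and adeles}
The following facts are standard; see \cite{Weil}. Let $F\subset\RR$ be a standard number field, with ring of integers $\OO$ and inverse different $\dd^{-1}$. Then $\OO$ and $\dd^{-1}$ are dual lattices in $F_\infty=F\otimes\RR$ under the trace pairing. Products over $\sigma$ range over all embeddings $F\to\mathbb{C}$. For a nonzero ideal $\mathfrak b$ and radii $\rho_\sigma=\rho_{\bar\sigma}$,
\begin{equation}\label{idealCount}
|\{y\in\mathfrak b\colon|\sigma y|\leq\rho_\sigma\text{ for all }\sigma\}|\lesssim1+\frac{\prod_\sigma\rho_\sigma}{\Nm\mathfrak b}.
\end{equation}
This holds because each nonzero element of $\mathfrak b$ has norm at least $\Nm\mathfrak b$ in absolute value.

Let $\Ad$ be the adele ring of $F$, with the Haar measure $\mu$ for which the lattice $F$ has covolume one. Let $\Ad_0=F_\infty\times\widehat\OO$. On $\Ad_0$, the measure $\mu$ is the product of the measure giving $\OO\subset F_\infty$ covolume one and the probability measure on $\widehat\OO$.

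Splitting off the given real place, write $\Ad=\RR\times\Ad'$ and $\mu=dx\times\mu'$. Then $F$ is dense in $\Ad'$, and multiplication by $t\in F^\times$ scales $\mu'$ by $1/|t|$. We also write $\mu$ and $\mu'$ for the product measures.

\section{Hyperplanes through a point}\label{hyperplaneSec}
Let $A\subset\RR^d$ be nondegenerate, with $|A|=n$. We call a tuple of points of $A$ \emph{$k$-poor} if it is affinely independent and its span contains at most $k$ points of $A$. Part (a) below is a form of Beck's theorem \cite{Beck}.

\begin{lem}\label{poorLem}
Let $\eps,t>0$ and $k\geq1$ be standard.
\begin{enumerate}
\item[(a)] If $k$ is large in terms of $d$ and $\eps$, then all but $\eps n^d$ bases in $A^d$ are $k$-poor.
\item[(b)] Each point $y$ of projective space lies on $H(x)$ for at most $dkn^{d-1}$ $k$-poor bases $x$.
\item[(c)] There are $O(n)$ points $y$ that lie on $H(x)$ for at least $tn^{d-1}$ $k$-poor bases $x$.
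\end{enumerate}
\end{lem}
\begin{proof}
We begin with (b). Let $i$ be least so that $y$ lies in the span of $x_0,\ldots,x_i$. This span is determined by $y,x_0,\ldots,x_{i-1}$. Given these points, there are thus at most $k$ choices for $x_i$.

For (a), we define sets $A=A_0\supset A_1\supset\cdots\supset A_{d-1}$, where $A_i$ depends on $x_0,\ldots,x_{i-1}$. The projection $\pi_i$ from the span of these points will be defined and at most $b_i$-to-one on $A_i$. Here $\pi_0$ is the identity and $b_0=1$.

Given $x_i\in A_i$ with $i\leq d-2$, let $A_{i+1}$ consist of those $z\in A_i$ for which $\pi_i(z)\neq\pi_i(x_i)$ and the line joining these two points contains at most $r_i$ points of $\pi_i(A_i)$. We may take $b_{i+1}=b_ir_i$. Each line lifts to a flat of dimension at most $d-1$, so it contains $o(n)$ points of $\pi_i(A_i)$. By \eqref{STsums}, the number of pairs $(x_i,z)\in A_i^2$ with $z\notin A_{i+1}$ is $O(b_i^2n^2/r_i)+o(n^2)$.

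Choosing $r_0,r_1,\ldots$ successively, we can ensure that all but $\eps n^d/2$ bases have $x_i\in A_i$ for every $i$. By the argument for (b), each $y\in A$ lies on $H(x)$ for at most $(\sum b_i)n^{d-1}$ of these bases. Summing over $y$ and using Markov's inequality gives (a).

For (c), we prove a more general statement by induction on $j$. Take a multiset of at most $n$ points in projective space, and define $k$-poor tuples by counting with multiplicity. Call $y$ \emph{$t$-popular} if it lies in the span of at least $tn^{j-1}$ $k$-poor $j$-tuples. We claim that at most $C(j,k,t)n$ points are $t$-popular. This is clear for $j=1$.

Let $j\geq2$, and suppose $Y$ is a set of $Mn$ $t$-popular points outside the multiset, with $M$ a large standard integer. If a $k$-poor $j$-tuple begins with $x$, then its other entries project from $x$ to a $k$-poor $(j-1)$-tuple of the projected multiset. By the argument for (b), at most $jkn^{j-2}$ such tuples have a given $y\in Y$ in their span.

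Mark the pair $(x,y)$ if at least $\frac t2n^{j-2}$ of them do. There are at least $cMn^2$ marked pairs, where $c=t/(2jk)$. By induction, the marked pairs with a given $x$ lie on at most $C'n$ lines, where $C'=C(j-1,k,t/2)$. Thus at least $cMn^2/2$ marked pairs lie on lines containing at least $r=cM/(2C')$ points of $Y$.

The line through a marked pair contains at most $k$ points of the multiset. By \eqref{STsums},
\[
cMn^2\lesssim k\big((Mn)^2/r^2+Mn\log(Mn)\big)=k(2C'/c)^2n^2+o(n^2),
\]
with an absolute implicit constant. This bounds $M$ in terms of $j$, $k$ and $t$.
\end{proof}

\begin{defn}
A linearly independent tuple $v$ is $B$-good for $A$ if at most $B|A|$ pairs $(z,z')\in A^2$ satisfy $\ell_v(z)=\ell_v(z')$.
\end{defn}

By Cauchy--Schwarz, if $v$ is $B$-good then $|\ell_v(Z)|\geq|Z|^2/(B|A|)$ for each $Z\subset A$.

\begin{cor}\label{goodCor}
Let $A$ be nondegenerate, with $|A|=n$.
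\begin{enumerate}
\item[(a)] For each standard $\eps>0$ there is a standard $B=B(d,\eps)$ so that $v(x)$ is $B$-good for all but $\eps n^d$ bases $x\in A^d$.
\item[(b)] $|V(A)|\geq c_dn$, where $c_d>0$ depends only on $d$.
\item[(c)] If $|A-A|\lesssim n$, then $|\ell_v(A_v)|\gtrsim n$ for $\gtrsim n^{d-1}$ tuples $v\in(A-A)^{d-1}$.
\end{enumerate}
\end{cor}
\begin{proof}
For $z\neq z'$, we have $\ell_{v(x)}(z)=\ell_{v(x)}(z')$ exactly when $H(x)$ contains the point at infinity in direction $z-z'$. Sum Lemma \ref{poorLem}(b) over all pairs, and use Markov's inequality and Lemma \ref{poorLem}(a). This gives (a), and (b) follows.

For (c), take $\eps=1/2$. The sum of $|A_v|$ over good $v$ is at least $n^d/2$. It has $O(n^{d-1})$ nonzero terms, each at most $n$. Thus $|A_v|\gtrsim n$ for $\gtrsim n^{d-1}$ good $v$.
\end{proof}

\section{Few volumes force additive structure}
In this section and the next two, $P$ is nondegenerate, $|P|=n$, and $V=V(P)$ satisfies $|V|\lesssim n$.

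\subsection{Shrinking the base}
\begin{lem}\label{collisionLem}
There is a standard $\eta>0$ so that at least $\eta n^d$ bases $x\in P^d$ satisfy $|\ell_{v(x)}(P)|\leq(1-\eta)n$.
\end{lem}
\begin{proof}
Suppose not. By saturation, there is an infinitesimal $\eta$ so that all but $\eta n^d$ bases satisfy $|\ell_{v(x)}(P)|>(1-\eta)n$. Call these bases \emph{faithful}. If $x$ is faithful and $Z\subset P$, then $[x,z]$ takes at least $|Z|-\eta n$ values as $z$ ranges over $Z$.

Call an interval $[a,b]\subset(0,\infty)$ \emph{short} if $b\lesssim a$. Since $|V|\lesssim n$, we have the following principle.
\begin{itemize}
\item[($\ast$)] Fix standard $c,B>0$. The numbers $\Delta$ for which at least $cn$ elements of $V$ have absolute value in $[\Delta/B,B\Delta]$ lie in finitely many short intervals.
\end{itemize}

Apply Theorem \ref{isotropy} to the vectors $(p,1)$. Write $\hat p=T(p,1)$ and $u_p=\hat p/|\hat p|$, so that $|[x]|=|\det(\hat x_0,\ldots,\hat x_d)|$. There is a unit vector $\omega$ and a number $L_0>0$ with $\langle\hat p,\omega\rangle=L_0$ for all $p\in P$. By isotropy, $\langle u_p,\omega\rangle\gtrsim1$ on a set $P_0\subset P$ of size $\gtrsim n$. Thus $|\hat p|\sim L_0$ on $P_0$.

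Let $\zeta_0$ lie in the support of the standard part of the distribution of $u_p$, $p\in P_0$. By isotropy, the corresponding support for $P$ spans $\RR^{d+1}$, so we can extend $\zeta_0$ to a basis $\zeta_0,\ldots,\zeta_d$ from it. For a small standard $r>0$, define
\[
Z_0=\{p\in P_0\colon|u_p-\zeta_0|<r\},\qquad Z_i=\{p\in P\colon|u_p-\zeta_i|<r\}\quad(1\leq i\leq d).
\]
Each of these sets has size $\gtrsim n$.

If $z_i\in Z_i$ for all $i$, then $|[z_0,\ldots,z_d]|\sim L_0\prod_{i\geq1}|\hat z_i|$. By ($\ast$), this product lies in finitely many short intervals as $(z_1,\ldots,z_d)$ ranges over faithful bases. Given $i\geq1$, fix the other entries so that all but $o(n)$ choices of $z_i$ give a faithful base. We find a subset of $Z_i$ of size $\gtrsim n$ on which $|\hat z|\sim L_i$, for some $L_i$. Replace each $Z_i$ by this subset.

Now let $z\neq z'$ be points of $Z_0$. The unit vector in direction $u_{z'}-u_z$ has inner product $O(r)$ with $\zeta_0$. Hence for some $j\geq1$, its $j$-th coordinate in the basis $\zeta$ is bounded away from zero, independently of $r$. If $r$ was chosen small enough, then for all choices of $z_i\in Z_i$,
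\begin{equation}\label{shortEdge}
\big|[z,z',(z_i)_{i\neq0,j}]\big|\sim|u_z-u_{z'}|\,\frac{L_0}{L_j}\prod_{i=0}^dL_i.
\end{equation}

Call the pair $z\neq z'$ \emph{ordinary} if at most $\eta^{1/2}n^{d-2}$ of its completions to a base are not faithful. All but $o(n^2)$ pairs are ordinary. For an ordinary pair, choose $k\notin\{0,j\}$, which is possible as $d\geq2$. Then choose $z_i\in Z_i$ for $i\notin\{0,j,k\}$ so as to obtain a faithful base, and let $z_k$ range over $Z_k$. By \eqref{shortEdge} and ($\ast$), the distances $|u_z-u_{z'}|$ of ordinary pairs lie in finitely many short intervals.

The set $Z_0$ contains arbitrarily large standard finite sets in which all pairs are ordinary. By Ramsey's theorem, one of our short intervals contains all the distances of arbitrarily large finite subsets of $\RR^{d+1}$. A volume comparison shows that this is impossible.
\end{proof}

\begin{cor}\label{fewDirections}
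There is a set of $O(n)$ directions that contains the direction of $z-z'$ for $\gtrsim n^2$ pairs $z\neq z'$ in $P$.
\end{cor}
\begin{proof}
Use Lemmas \ref{collisionLem} and \ref{poorLem}(a). For a suitable standard $k$, there are $\gtrsim n^{d+1}$ triples $(x,z,z')$ in which $x$ is $k$-poor and $H(x)$ contains the direction of $z-z'$. By Lemma \ref{poorLem}(b), there are $\gtrsim n^2$ pairs that each occur in $\gtrsim n^{d-1}$ triples. Now apply Lemma \ref{poorLem}(c).
\end{proof}

\subsection{From few directions to large energy}
\begin{prop}\label{energyProp}
$E(P)\gtrsim n^3$.
\end{prop}
\begin{proof}
Choose one vector $e$ in each direction from Corollary \ref{fewDirections}. By \eqref{STsums}, we can assume that the pairs in that corollary lie on lines containing $O(1)$ points of $P$. Hence for $\gtrsim n^2$ pairs $(z,e)$ we can choose $\lambda(z,e)\neq0$ with $z+\lambda(z,e)e\in P$.

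A \emph{star} is a pair $(z,\mathbf e)$, where $\mathbf e=(e_1,\ldots,e_{d-1})$ and each $\lambda(z,e_i)$ is defined. By H\"older's inequality there are $\gtrsim n^d$ stars. Distinct stars give distinct bases $(z,(z+\lambda(z,e_i)e_i)_i)$. By Corollary \ref{goodCor}(a), there is a set $\mathcal E$ of $\gtrsim n^{d-1}$ tuples $\mathbf e$, each of which is $O(1)$-good for $P$ and belongs to $\gtrsim n$ stars.

Fix $\mathbf e\in\mathcal E$, and write $\lambda_{\mathbf e}(z)=\prod_i\lambda(z,e_i)$. For each star $(z,\mathbf e)$, the map
\[
\phi_z(t)=\lambda_{\mathbf e}(z)\big(t-\ell_{\mathbf e}(z)\big)
\]
sends $\ell_{\mathbf e}(P)$ into $V$. Since $\mathbf e$ is good, $|\ell_{\mathbf e}(P)|\gtrsim n$, and we can choose $\gtrsim n$ of these maps with distinct zeros. By Theorem \ref{Elekes}, there is a set $Z$ of $\gtrsim n$ of the chosen points for which the graphs of $\phi_z$ are parallel or concurrent.

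\medskip
\noindent{\bf The concurrent case is rare.} Suppose the graphs pass through $(t_0,u_0)$. Then $u_0\neq0$. With $f=\ell_{\mathbf e}-t_0$, we have
\[
\phi_z(\ell_{\mathbf e}(w))=u_0\big(1-f(w)/f(z)\big),
\]
so $|f(P)/f(Z)|\lesssim n$. By the Pl\"unnecke--Ruzsa inequalities and Freiman's theorem, $f(P)\setminus\{0\}$ lies in a multiplicative group of rank $O(1)$.

Suppose this happens for $d+2$ tuples whose forms $\ell_{\mathbf e}$ are pairwise non-proportional. The corresponding affine functions satisfy a minimal linear relation $a_1f_1+\cdots+a_jf_j=0$. Each proper subsum is a nonzero affine function, so it vanishes at $o(n)$ points of $P$. At the remaining points, Theorem \ref{unitEq} shows that $f_1/f_j$ takes finitely many values. These points therefore lie on finitely many hyperplanes, which is impossible.

Thus in the concurrent case the kernel of $\ell_{\mathbf e}$ is one of at most $d+1$ subspaces. By nondegeneracy, this accounts for $o(n^d)$ stars, and hence for $o(n^{d-1})$ tuples in $\mathcal E$.

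\medskip
\noindent{\bf The parallel case.} We now have $\lambda_{\mathbf e}(z)=\lambda_{\mathbf e}(z')$ for $\gtrsim n^{d+1}$ triples $(z,z',\mathbf e)$. For $\gtrsim n^2$ pairs $(z,z')$, we can fix $e_2,\ldots,e_{d-1}$ and obtain $r\neq0$ so that $\lambda(z',e_1)=r\lambda(z,e_1)$ for $\gtrsim n$ vectors $e_1$. The homothety $w\mapsto z'+r(w-z)$ then sends $z$ to $z'$ and sends $\gtrsim n$ points of $P$ into $P$. Each homothety arises from at most $n$ pairs, so we obtain $\gtrsim n$ distinct ones.

Project to $\RR$ by a generic linear form $\pi$, and apply Theorem \ref{Elekes} to the graphs of the induced maps in $\pi(P)\times\pi(P)$. Suppose $\gtrsim n$ graphs are concurrent. The corresponding homotheties have distinct ratios, so any two agree at exactly one point. As $\pi$ is generic, all of these points coincide. The homotheties thus have the form $w\mapsto p'+r(w-p)$ with $p,p'$ fixed. Some $w\neq p$ then has $\gtrsim n$ distinct collinear images in $P$, which is impossible.

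Hence $\gtrsim n$ of the homotheties have the same ratio $r$. This gives $\gtrsim n^3$ solutions in $P$ of $a-a'=r(b-b')$. By Cauchy--Schwarz, the number of such solutions is at most $E(P)$.
\end{proof}

\section{Finding the number field}
We will place part of $P$ in a progression of rank $m$, and its determinants in a progression of rank $s$. Shrinking the first progression gives a lower bound for $m$, while enlarging it gives an upper bound. The two bounds are compatible only if the second progression comes from a field of degree $s$.

\begin{prop}\label{fieldProp}
There is a standard number field $F\subset\RR$ so that, after an invertible affine map,
\[
0\in P\subset\OO^d\qquad\text{and}\qquad\prod_\sigma\max_{y\in V(P)}|\sigma y|\lesssim n.
\]
\end{prop}
\begin{proof}
{\bf Step 1: two progressions.} Apply Proposition \ref{energyProp}, the Balog--Szemer\'edi--Gowers theorem \cite[Chapter 2]{TV}, and Theorem \ref{Freiman}. After translating $P$, we obtain a long progression $G\subset\RR^d$ with $|G|\sim n$ so that $A=P\cap G$ has size $\gtrsim n$. Let $m$ be its rank, and let $\Lambda=\Lambda(G)$. Let $\VV\subset G(2)^{d-1}$ be the set of tuples from Corollary \ref{goodCor}(c).

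Fix $a\in A$. For $v\in\VV$, the set $B_v=\ell_v(a-A_v)$ has size $\gtrsim n$, and by \eqref{basicInclusion} it lies in $V\cap\ell_v(G(2))$. By Cauchy--Schwarz, there is $v^0\in\VV$ so that $|B_v\cap B_{v^0}|\gtrsim n$ for $\gtrsim n^{d-1}$ tuples $v\in\VV$.

The set $X=\ell_{v^0}(G(2))$ satisfies $|X+X|\leq|G(4)|\lesssim|X|$. It is therefore covered by finitely many translates of a long progression $G'\subset\RR$ with $|G'|\sim n$. Let $s$ be the rank of $G'$, let $g_i'$ and $N_i'$ be its generators and lengths, and let $\Lambda'=\Lambda(G')$.

For each of the tuples $v$ just found, $\ell_v$ takes finitely many values modulo $\Lambda'$ on $\gtrsim n$ points of $G(2)$. Lemma \ref{rigidity} gives $\ell_v(\Lambda)\subset\Lambda'$. Applying the lemma again, now in the variable $v$, gives $\det(\Lambda^d)\subset\Lambda'$.

We may divide the $g_i'$ by a standard integer and multiply the $N_i'$ by a standard integer without changing $\Lambda'$. By saturation we can thus assume
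\begin{equation}\label{detInG}
\det(G(2)^d)\subset G'.
\end{equation}
By Remark \ref{rigidityRem}, each $B_v$ spans $\Lambda'$. Hence $\ell_v(\Lambda)=\Lambda'$ for every $v\in\VV$.

\medskip
\noindent{\bf Step 2: shrinking $G$.} Let $j$ be a standard positive integer. If $y\in\det(G(2/j)^d)$, then both $y$ and $j^dy$ lie in $G'$. Coordinates in $\langle G'\rangle$ are unique, so $y\in G'(j^{-d})$. Thus $V(G(1/j))\subset G'(j^{-d})$. The set $G(1/j)$ is nondegenerate, so Corollary \ref{goodCor}(b) gives
\[
c_dj^{-m}|G|\leq(1+o(1))j^{-ds}|G'|.
\]
Since $j$ is arbitrary, $m\geq ds$.

\medskip
\noindent{\bf Step 3: the field.} Define $F=\{t\in\RR\colon t\Lambda'\subset\Lambda'\}$. This is a ring containing the standard rationals. If $t\in F$, then by saturation $qtG'\subset G'(C)$ for standard positive integers $q,C$. In coordinates, multiplication by $qt$ is internal and additive. It is therefore given by an integer matrix $M$, and $|M_{ik}|\lesssim N_i'/N_k'$.

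After conjugation by a diagonal matrix, the entries of $M$ are $O(1)$. Hence the characteristic polynomial of $M$ has standard integer coefficients. Since $qtg_k'=\sum_iM_{ik}g_i'$, the number $qt$ is a root. Thus each element of $F$ is a standard algebraic number of degree at most $s$. It follows that $F$ is a number field of some degree $D\leq s$.

\medskip
\noindent{\bf Step 4: enlarging $G$.} Fix $v\in\VV$. If $w=\sum t_iv_i$, then replacing $v_i$ by $w$ multiplies $\ell_v$ by $t_i$. Since $\ell_v(\Lambda)=\Lambda'$, we obtain
\begin{equation}\label{kernelCoeffs}
w=\sum t_iv_i\quad\text{and}\quad\det(w,\Lambda,\ldots,\Lambda)\subset\Lambda'\qquad\Longrightarrow\qquad t_1,\ldots,t_{d-1}\in F.
\end{equation}
In particular, $W=\langle G\rangle\cap\ker\ell_v$ is a countable group of rank at most $(d-1)D$. The set $W\cap G$ is internal and countable, so it is finite. Hence the map $\sum n_ig_i\mapsto(\st(n_i/N_i))_i$ embeds $W$ as a discrete subgroup of standard $\RR^m$. This gives $|W\cap G(2j)|\lesssim j^{(d-1)D}$, with a constant independent of $j$.

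On the other hand, \eqref{detInG} gives $\ell_v(G(j))\subset G'(j)$. By the pigeonhole principle, $|W\cap G(2j)|\gtrsim j^{m-s}$, again uniformly in $j$. Therefore
\[
(d-1)D\geq m-s\geq(d-1)s,
\]
and we conclude that $D=s$.

\medskip
\noindent{\bf Step 5: the remaining points.} Let $p\in P$. For each $v\in\VV$, the set $\ell_v(p-A_v)$ is an internal subset of $V$ of size $\gtrsim n$, and it lies in the coset $\ell_v(p)+\Lambda'$. Only finitely many cosets can contain such a set. By Lemma \ref{rigidity}, $\det(p,\Lambda,\ldots,\Lambda)\subset\Lambda'$.

Fix $v\in\VV$, and choose $w\in\Lambda$ with $\ell_v(w)=\ell_v(p)$. Applying \eqref{kernelCoeffs} to $p-w$ shows that $p$ lies in the $F$-span of $\Lambda$. Thus $V\subset\Lambda'$. After adjusting $G'$ as before, we have $V\subset G'$.

\medskip
\noindent{\bf Step 6: normalization.} The matrices $M/q$ from Step 3 make $\QQ^s$ an internal vector space over $F$. It has dimension one, since $D=s$. The map $\iota(n)=\sum n_ig_i'$ is $F$-linear.

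The $\OO$-module generated by $\ZZ^s$ contains $\ZZ^s$ with finite index. Since the class number is finite, this module has finite index in a free module $\OO u$. With $\theta=\iota(u)$, we have $V\subset\theta\OO$.

Identify $\RR^s$ with $F_\infty$ by sending $u$ to $1$. The box $\mathcal B=\{|n_i|\leq N_i'\}$ then has volume $\sim n$. Each element of a basis of $F$ maps $\mathcal B$ into $O(1)\mathcal B$, and hence so does each standard element of $F_\infty$. This applies to the idempotents, and to their multiples by $\sqrt{-1}$ at complex places. Thus $O(1)\mathcal B$ contains the product of the discs of radii $\max|\sigma(\mathcal B)|$. We conclude that $\prod_\sigma\max|\sigma(V/\theta)|\lesssim n$.

Finally, take a simplex in $P$ with determinant $\Delta\neq0$, and map it to $(0,e_1,\ldots,e_{d-1},(\Delta/\theta)e_d)$. This replaces $V$ by $V/\theta$, and by Cramer's rule it places $P$ in $F^d$. By Steinitz's theorem, the module generated by $P$ is $\OO b_1\oplus\cdots\oplus\OO b_{d-1}\oplus\mathfrak ab_d$, for a basis that we can scale to have determinant one. The fractional ideal $\mathfrak a$ is generated by determinants of points of $P$, so $\mathfrak a\subset\OO$. In this basis $P\subset\OO^d$.
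\end{proof}

\section{Almost every permitted volume occurs}\label{fillSec}

\subsection{The adelic limit}
Normalize $P$ as in Proposition \ref{fieldProp}. Define $R_\sigma=\max|\sigma(V)|$ and $N=\prod_\sigma R_\sigma$. By \eqref{idealCount} and Corollary \ref{goodCor}(b), we have $N\sim n$.

At each archimedean place, choose a simplex in $P$ that attains $R_\sigma$, and let $g_\sigma$ send the images of its edge vectors to the standard basis. These maps form an element $g\in GL_d(F_\infty)$. By Cramer's rule, $gP$ is bounded. The element $\gamma=\det g$ satisfies $|\gamma_\sigma|=1/R_\sigma$.

\begin{lem}\label{fineLem}
The lattices $g\OO^d$ and $\gamma\OO$ have bases of infinitesimal vectors. There is a long progression $G\supset P$ with $|G|\sim N$ and $gG$ bounded, whose generators $b_i$ form a $\ZZ$-basis of $\OO^d$. The vectors $gb_i$ are a reduced basis, and $N_i\sim1/|gb_i|$.
\end{lem}
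\begin{proof}
For the first statement, it suffices to show that the dual lattices contain no nonzero vector of length $O(1)$. For $\gamma\OO$, each nonzero dual vector has norm $\gtrsim N$ in absolute value.

A nonzero vector dual to $g\OO^d$ is an $F_\infty$-linear form $\xi$ with $\xi(g\OO^d)\subset\dd^{-1}$. If $|\xi|=O(1)$, then the $F$-linear form $w\mapsto\xi(gw)$ takes finitely many values on $P$. This contradicts nondegeneracy.

For the second statement, take a Minkowski reduced basis $gb_i$, and let $N_i=\lceil C/|gb_i|\rceil$ for a large standard $C$.
\end{proof}

For $p\in\OO^d$ write $\bar p=(gp,p)\in\Ad_0^d$, and for $y\in\OO$ write $\bar y=(\gamma y,y)\in\Ad_0$. These maps commute with $[\,\cdot\,]$. Give each point mass $1/N$. By Lemma \ref{fineLem}, the standard parts of the resulting measures on the two full lattices are the Haar measures $\mu$.

The sets $P$ and $V$ therefore give standard, compactly supported measures $f\mu$ on $\Ad_0^d$ and $\varphi\mu$ on $\Ad_0$. Their densities take values in $[0,1]$, and
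\begin{equation}\label{masses}
\int f\,d\mu=\st(n/N)>0,\qquad\int\varphi\,d\mu=\st(|V|/N).
\end{equation}

\begin{prop}\label{fillProp}
We have $\varphi([x])=1$ for almost every $x\in\{f>0\}^{d+1}$.
\end{prop}

\subsection{The circle method}
Fix a standard $\eps>0$, and take $B$ from Corollary \ref{goodCor}(a). Define
\[
\nu(y)=n^{-d-1}\big|\{(x,z)\in P^d\times P\colon v(x)\text{ is $B$-good},\ [x,z]=y\}\big|.
\]
Then $\nu$ is supported on $V$ and has mass at least $1-\eps$. Write $e(t)=e^{2\pi it}$. For $\alpha$ in the torus $F_\infty/\dd^{-1}$, which we give measure one,
\begin{equation}\label{nuHat}
\hat\nu(\alpha):=\sum_y\nu(y)e(\Tr\alpha y)=n^{-d-1}\sum_{v\text{ good}}S_v(\alpha)\overline{T_v(\alpha)}.
\end{equation}
Here $S_v$ and $T_v$ are the sums of $e(\Tr\alpha\ell_v(w))$ over $w\in P$ and $w\in P_v$, respectively. Only the $O(n^{d-1})$ tuples in $G(2)^{d-1}$ contribute. For good $v$, both $\|S_v\|_2^2$ and $\|T_v\|_2^2$ are at most $Bn$. Hence
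\begin{equation}\label{wiener}
\|\hat\nu\|_1\lesssim1/N.
\end{equation}
Define the major arcs $\mathfrak M_q=\{a+\gamma\xi\colon a\in q^{-1}\dd^{-1}/\dd^{-1},\ |\xi|\leq q\}$.

\begin{lem}\label{minorLem}
If $|\hat\nu(\alpha)|\gtrsim1$, then $\alpha\in\mathfrak M_q$ for some standard $q$.
\end{lem}
\begin{proof}
Call an internal character $\chi$ of $\OO^d$ \emph{major} if $\chi(qw)=e(\Tr\xi(gw))$ for all $w$, where $q$ is a standard positive integer and $\xi$ is an $F_\infty$-linear form with $|\xi|=O(1)$. The quotient $E$ of the character group by the major characters is torsion-free.

If the average of $\chi$ over $G$ has absolute value $\gtrsim1$, then $\chi(b_i)=e(O(1/N_i))$ for each $i$, so $\chi$ is major. Characters in distinct classes of $E$ are thus orthogonal on $G$ up to an infinitesimal. By Bessel's inequality, for each standard $c>0$ only finitely many classes contain a character with $|\sum_{w\in P}\chi(w)|\geq cn$.

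Let $\chi_v(w)=e(\Tr\alpha\ell_v(w))$. By \eqref{nuHat}, we have $|S_v(\alpha)|\gtrsim n$ for $\gtrsim n^{d-1}$ tuples $v\in G(2)^{d-1}$. The class of $\chi_v$ in $E$ is additive in each $v_i$, so Lemma \ref{rigidity} shows that $\chi_v$ is major for all $v\in G(2)^{d-1}$. By saturation, we can use the same $q$, and the same bound on the forms $\xi_v$, for all these $v$. Thus
\[
a_v(w)=q\alpha\ell_v(w)-\xi_v(gw)
\]
takes values in $\dd^{-1}$ on $\OO^d$.

Let $t>0$ be small and standard, and choose $v\in G(2t)^{d-1}$ that is $O(1)$-good for $G(t)$. Then $a_v(v_i)=-\xi_v(gv_i)$ has size $O(t)$, with a constant independent of $t$. It therefore vanishes if $t$ is small enough. Hence $a_v=\beta\ell_v$ for some $\beta\in F$.

Let $\mathfrak b=\ell_v(\OO^d)$, and let $\rho_\sigma=\max|\sigma\ell_v(G)|\lesssim R_\sigma$. Since $|\ell_v(G(t))|\gtrsim N$, the bound \eqref{idealCount} gives $\Nm\mathfrak b\lesssim1$ and $\rho_\sigma\sim R_\sigma$. As $\beta\mathfrak b\subset\dd^{-1}$, we have $(\Nm\mathfrak b)\beta\in\dd^{-1}$. Finally, $(q\alpha-\beta)\ell_v(w)=\xi_v(gw)$ is bounded on $G$. Thus $q\alpha-\beta$ has size $O(1/R_\sigma)=O(|\gamma_\sigma|)$ at each place, as required.
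\end{proof}

\begin{proof}[Proof of Proposition \ref{fillProp}]
By \eqref{wiener}, $\nu\lesssim1/N$ pointwise. The standard part of the image of $\nu$ in $\Ad_0$ is therefore $\rho\mu$, where $\rho$ is bounded and compactly supported.

Let $\delta>0$ be standard. By Lemma \ref{minorLem} and saturation, $|\hat\nu|\leq\delta$ outside $\mathfrak M_q$ for some standard $q$. Using \eqref{wiener} on this complement gives
\[
N\sum_y\nu(y)^2\leq\sum_{a\in q^{-1}\dd^{-1}/\dd^{-1}}\int_{|\xi|\leq q}|\hat\nu(a+\gamma\xi)|^2d\xi+O(\delta).
\]
The dual of $\Ad_0$ is $F_\infty\times F/\dd^{-1}$, and $\hat\nu(a+\gamma\xi)$ is infinitely close to $\hat\rho(\xi,a)$ on the range above. By Plancherel's theorem, $\st(N\sum\nu^2)\leq\|\rho\|_2^2$.

Let $\psi$ be a standard real continuous function on $\Ad_0$ with compact support. Since $\nu$ vanishes outside $V$,
\[
\int(1-\varphi)\psi^2\,d\mu\leq\st\Big(\frac1N\sum_{y\in\OO}\big(N\nu(y)-\psi(\bar y)\big)^2\Big)\leq\|\rho-\psi\|_2^2,
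\]
where the second inequality comes from expanding the square. Letting $\psi\to\rho$ in $L^2$, we see that $\varphi=1$ almost everywhere on $\{\rho>0\}$.

The image of the probability measure $(f\mu/\int f)^{d+1}$ under $[\,\cdot\,]$ is the sum of $\rho\mu$ and a positive measure of mass at most $\eps$. It therefore gives $\{\varphi<1\}$ mass at most $\eps$. Since $\eps$ was arbitrary, the result follows.
\end{proof}

\section{An adelic Macbeath inequality}
All objects in this section are standard, and all sets are Borel. The constant $\kappa_d$ will come from the given real place. We will show that nothing is lost at the other places taken together.

\subsection{The real place}
The next lemma follows Macbeath's symmetrization argument \cite{Mac}.

\begin{lem}\label{realLem}
Let $A_0,\ldots,A_d\subset\RR^d$ each have measure greater than $\tau>0$. Let $Y\subset\RR$, and suppose $[x]\in Y$ for almost every $x\in\prod A_i$. Then $Y$ has measure at least $2\kappa_d\tau$.
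\end{lem}
\begin{proof}
Choose compact sets $C_i$ of measure $\tau$ that consist of density points of $A_i$. The map $[\,\cdot\,]$ is a submersion wherever it is nonzero. Thus each nonzero element of the image $I=[C_0,\ldots,C_d]$ is a density point of $Y$, and it suffices to bound the measure of $I$.

Write $x_i=(q_i,s_i)\in\RR^{d-1}\times\RR$. Then $[x]=\sum c_i(q)s_i$. If the fibers of the $C_i$ above $q$ are nonempty and have measures $L_i$, then their image has measure at least $\sum|c_i(q)|L_i$. After Steiner symmetrization, their image is the centered interval of exactly this length. Hence symmetrizing all the $C_i$ in one direction replaces $I$ by a centered interval of no larger measure.

A common sequence of symmetrizations makes every $C_i$ converge in measure to the centered ball of volume $\tau$ \cite{BLL}. This ball contains a simplex with determinant $\kappa_d\tau$, so the lengths of the intervals tend to a limit of at least $2\kappa_d\tau$.
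\end{proof}

\subsection{The remaining places}
For $\Omega\subset(\Ad')^k$ and $y\in\Ad'$, let $\Omega^y\subset(\Ad')^{k-1}$ be the slice with last coordinate $y$. Write $s(y)=\mu'(\Omega^y)$.

\begin{lem}\label{smallSimplex}
Let $\Omega\subset(\Ad')^k$ be relatively compact, and suppose $\lambda\mu'(\Omega)>1$. Then there are $t_1,\ldots,t_k\in F^k$ with $0<|\det(t_1,\ldots,t_k)|<\lambda$ so that $\Omega\cap\bigcap_i(\Omega-t_i)$ has positive measure.
\end{lem}
\begin{proof}
We use induction, starting from the trivial case $k=0$. The set $\{(x,y)\in\Ad\colon0<x<\lambda s(y)\}$ has measure greater than one. It therefore meets its translate by some $h\in F$, $h>0$, in positive measure. Thus for a set of $y$ of positive measure, we have $\lambda s(y)>h$ and $s(y-h)>0$.

For each such $y$, apply the induction hypothesis to $\Omega^y$ and $\lambda/h$. We obtain $t_1,\ldots,t_{k-1}\in F^{k-1}$ for which $S=\Omega^y\cap\bigcap_i(\Omega^y-t_i)$ has positive measure. The function $u\mapsto\mu'(S\cap(\Omega^{y-h}-u))$ is continuous and not identically zero. Since $F$ is dense in $\Ad'$, it is positive at some $u\in F^{k-1}$.

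There are countably many choices of $t_i$ and $u$, so one choice works for a set of $y$ of positive measure. The vectors $(t_i,0)$ and $(u,-h)$ have the required properties.
\end{proof}

\begin{lem}\label{hiddenLem}
Let $d\geq2$, let $\Omega\subset(\Ad')^d$ be relatively compact, and let $Y\subset\Ad'$. If $[x]\in Y$ for almost every $x\in\Omega^{d+1}$, then $\mu'(Y)\geq\mu'(\Omega)$.
\end{lem}
\begin{proof}
We can assume $\mu'(\Omega)>0$. Call a tuple $v$ of $d-1$ vectors \emph{typical} if $\ell_v(z-x_0)\in Y$ for almost every $(x_0,z)\in\Omega_v\times\Omega$. Almost every $v$ is typical.

We first arrange that every linearly independent $t\in(F^d)^{d-1}$ is typical. All these tuples lie in one orbit of $SL_d(\Ad')$. This orbit contains each tuple that is independent at the archimedean places and is integral of full rank modulo every prime. It has positive measure, because
\[
\prod_{\mathfrak p}\prod_{j=2}^d\big(1-(\Nm\mathfrak p)^{-j}\big)>0.
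\]
The action preserves $\mu'$. By Fubini's theorem, some $v$ in the orbit has $hv$ typical for almost every $h\in SL_d(\Ad')$. By transitivity, the same holds for every $v$ in the orbit. Choose $h$ that works for all the countably many $t$, and replace $\Omega$ by $h^{-1}\Omega$. This changes neither its measure nor its determinants.

Let $s^*$ be the essential supremum of $s(y)$, and let $\lambda>1/s^*$. Apply Lemma \ref{smallSimplex} to the slices with $\lambda s(y)>1$. By countability, we obtain a tuple $t$ of vectors in $F^{d-1}\times\{0\}$ with $\mu'(\Omega_t)>0$ and $\ell_t(w)=\Delta w_d$, where $\Delta\in F$ and $0<|\Delta|<\lambda$.

Since $t$ is typical, $Y$ contains almost all of a translate of $\Delta\cdot\{s>0\}$. Therefore
\[
\mu'(Y)\geq\frac{\mu'(\{s>0\})}{|\Delta|}\geq\frac{\mu'(\Omega)}{\lambda s^*}.
\]
Now let $\lambda\to1/s^*$.
\end{proof}

\begin{prop}\label{adelicProp}
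Let $d\geq2$, let $U\subset\Ad^d$ be relatively compact, and let $Y\subset\Ad$. If $[x]\in Y$ for almost every $x\in U^{d+1}$, then $\mu(Y)\geq2\kappa_d\mu(U)$.
\end{prop}
\begin{proof}
Let $a(\xi)$ be the measure of the real fiber of $U$ above $\xi\in(\Ad')^d$. Let $b(y)$ be the measure of the real fiber of $Y$ above $y\in\Ad'$. Fix $\tau>0$. By Fubini's theorem and Lemma \ref{realLem}, we have $b([\xi_0,\ldots,\xi_d])\geq2\kappa_d\tau$ for almost every tuple in $\{a>\tau\}^{d+1}$. Lemma \ref{hiddenLem} gives
\[
\mu'(\{b\geq2\kappa_d\tau\})\geq\mu'(\{a>\tau\}).
\]
Integrate over $\tau>0$.
\end{proof}

\section{The distinct volumes bound}
We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{mainThm}]
Suppose the theorem fails for some $d$ and $\eps$. Choose a counterexample with $\delta=1/j$ for each $j$, and let $P$ be their ultraproduct. Then $P$ is nondegenerate and $|V|\leq2(\kappa_d-\eps)n+1$.

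Let $f$ and $\varphi$ be as in Section \ref{fillSec}. By Proposition \ref{fillProp}, we can apply Proposition \ref{adelicProp} with $U=\{f>0\}$ and $Y=\{\varphi=1\}$. Using \eqref{masses} and $f\leq1$, we obtain
\[
\st(|V|/N)\geq\mu(Y)\geq2\kappa_d\mu(U)\geq2\kappa_d\st(n/N).
\]
Since $\st(n/N)>0$, this is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inverseThm}]
Enumerate the real number fields. If the theorem fails, then for each $j$ there is a counterexample with $\delta=1/j$, $C'=j$, and the list of the first $j$ fields. Proposition \ref{fieldProp} applies to their ultraproduct. It gives one field and one constant that work for infinitely many $j$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{superlinear}]
Otherwise there is a nondegenerate ultraproduct $P$ with $|V|\lesssim n$ and no $k$ points on a line. By Lemma \ref{fineLem}, an affine image of $P$ has positive density in a long progression. It therefore has positive density in some arithmetic progression of infinite length. That progression lies on a line, which is a contradiction.
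\end{proof}

\end{document}
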